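\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}
\title{On the sharpness of the abstract lower bound for singular perturbation problems with a differential constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For energies $\frac1\e\int_\Omega F(\e^n\nabla^nv,\dots,\e\nabla v,v)\,dx$ with curl and divergence constraints, Poliakovsky proved a lower bound $K^*$ and an upper bound $K_{per}$ at $BV$ limits. He conjectured that $K^*$ is the $\Gamma$-limit and asked whether $K^*=K_{per}$. We raise the lower bound to $K_{per}$, in every dimension, for two classes of problems. The first consists of gradient problems with two wells of power growth, with no symmetry or smallness assumption. The second contains the Aviles--Giga functional, whose $\Gamma$-limit on $BV$ gradients is thereby identified. We then show that both statements are false in general, already for $\int\e|\nabla^2u|^2+\frac1\e W(\nabla u)$ with a coercive potential $W$ of any prescribed finite smoothness. In this example the $\Gamma$-limit is not a surface integral.
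\end{abstract}

\section{Introduction}

\begin{definition}
Let $I_\e$, $\e>0$, be functionals on a metric space with values in $[0,+\infty]$. The number $(\Gamma\text{-}\liminf I_\e)(v)$ is the infimum of $\liminf_{\e\to0}I_\e(v_\e)$ over all families $v_\e\to v$. The number $(\Gamma\text{-}\limsup I_\e)(v)$ is defined in the same way with $\limsup$. If they agree, their common value is the $\Gamma$-limit at $v$.
\end{definition}

To find a $\Gamma$-limit one has to match a lower bound, valid for all families, with an upper bound, attained by one family. We ask whether the known bounds match for
\begin{equation}\label{energy}
I_\e(v;\Omega)=\frac1\e\int_\Omega F\big(\e^n\nabla^nv,\dots,\e\nabla v,v\big)\,dx,\qquad v=(\nabla u,h,\psi),\quad \Div h=0 .
\end{equation}
Here $\Omega\subset\R^N$ is open, $N\ge2$, and $F\ge0$ is continuous. The fields $u,h,\psi$ take values in $\R^k,\R^{l\times N},\R^m$, and $h,\psi$ may be absent. We write $\B(\Omega)$ for the set of locally integrable $v$ of this form, and put $I_\e=+\infty$ outside $\B(\Omega)\cap W^{n,1}_{loc}$. There are two principal examples.
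\begin{itemize}
\item The two-gradient model of solid-solid phase transitions,
\begin{equation}\label{twograd}
\int_\Omega\e|\nabla^2u|^2+\frac1\e W(\nabla u)\,dx .
\end{equation}
\item The Aviles--Giga functional, in which $u$ is scalar,
\begin{equation}\label{AG}
\int_\Omega\e|\nabla^2u|^2+\frac1\e\big(1-|\nabla u|^2\big)^2dx .
\end{equation}
\end{itemize}

\begin{definition}
Let $Q(\nu)$ be a unit cube centered at $0$ whose edges are parallel to an orthonormal basis $\nu,\nu_2,\dots,\nu_N$. Let $\eta=v^\pm$ on $\{\pm x\cdot\nu>0\}$. Fix $p\ge1$ and define, in the $L^p$ topology,
\[
E_{abst}(v^+,v^-,\nu)=\big(\Gamma\text{-}\liminf I_\e(\cdot\,;Q(\nu))\big)(\eta).
\]
Let $E_{per}(v^+,v^-,\nu)$ be the infimum of $I_\e(\zeta;Q(\nu))$ over all $\e>0$ and all $\zeta\in C^n\cap\B(\R^N)$ that have periods $\nu_2,\dots,\nu_N$ and equal $v^\pm$ for $\pm x\cdot\nu\ge\frac12$. For $v\in\B(\Omega)\cap BV\cap L^\infty$ with $F(0,\dots,0,v)=0$ a.e., set
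\[
K^*(v)=\int_{\Omega\cap J_v}E_{abst}(v^+,v^-,\nu_v)\,d\mathcal H^{N-1},\qquad
K_{per}(v)=\int_{\Omega\cap J_v}E_{per}(v^+,v^-,\nu_v)\,d\mathcal H^{N-1}.
\]
\end{definition}

Rescaling a periodic profile shows that $E_{abst}\le E_{per}$. The two bounds are the following.

\begin{theorem}[Poliakovsky]\label{pol}
Let $v\in\B(\Omega)\cap BV\cap L^\infty$ satisfy $F(0,\dots,0,v)=0$ a.e.\ in $\Omega$.
\begin{itemize}
\item[(a)] \cite[Theorem 1.2]{PII} We have $(\Gamma\text{-}\liminf I_\e)(v)\ge K^*(v)$.
\item[(b)] \cite[Theorem 1.1]{PI} If $F\in C^1$ and $v$ has an extension in $\B(\R^N)\cap BV\cap L^\infty$ with $|Dv|(\partial\Omega)=0$, then $(\Gamma\text{-}\limsup I_\e)(v)\le K_{per}(v)$.
\end{itemize}
\end{theorem}

In \cite{PI,PII} it is conjectured that $K^*$ is always the $\Gamma$-limit on $BV\cap L^\infty$, and it is asked whether $K^*=K_{per}$. When only $\psi$ is present, both statements are proved in \cite{PII} under standard growth conditions.

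With a constraint, the known results need more structure. For \eqref{twograd} with two wells, Conti, Fonseca and Leoni \cite{CFL} obtained $K^*=K_{per}$ either under a hypothesis that makes the optimal profile one-dimensional, or under a reflection symmetry of $W$. They also showed that one-dimensional profiles need not be optimal. Deutsch \cite{D} removed the symmetry for $N=2$, assuming instead a bound on $E_{abst}$ in terms of the geodesic distance between the wells. Davoli, Deutsch, Friedrich and Stinson \cite{DDFS} treated wells that depend on $x$, with one-dimensional profiles. Frame-indifferent wells were treated by Conti and Schweizer \cite{CS} in the plane, and by Davoli and Friedrich \cite{DF} in higher dimensions with an additional anisotropic penalization.

For \eqref{AG} with $N=2$, the $\Gamma$-limit on $BV$ gradients is given by one-dimensional profiles \cite{JK,AG,ADM,CDL,P07}. De Lellis \cite{DL} showed that this fails for $N\ge3$. To our knowledge the limit has not been identified in those dimensions.

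Our first result replaces $K^*$ by $K_{per}$ in Theorem \ref{pol}(a) for two wells, with no assumption beyond growth.

\begin{theorem}\label{main}
Let $\W=\{A^+,A^-\}$, where $A^\pm=(\xi^\pm,h^\pm,\psi^\pm)$ satisfy
\[
\xi^+-\xi^-=a\otimes\nu\ne0,\qquad (h^+-h^-)\nu=0,\qquad|\nu|=1.
\]
Let $1<q\le p<\infty$, with $q=p$ if $n\ge2$, and let $F$ be continuous with
\begin{equation}\label{growth}
\frac1C\Big(|P_n|^q+\dist(v,\W)^p\Big)\le F(P_n,\dots,P_1,v)\le C\Big(\sum_{j=1}^n|P_j|^q+\dist(v,\W)^p\Big).
\end{equation}
Then $E_{abst}(A^+,A^-,\pm\nu)=E_{per}(A^+,A^-,\pm\nu)$. On every bounded Lipschitz domain $\Omega$, the functionals $I_\e$ $\Gamma$-converge in $L^p(\Omega)$. The limit is $K_{per}$ on $\B(\Omega)\cap BV(\Omega;\W)$ and $+\infty$ elsewhere.
\end{theorem}

In particular, this covers \eqref{twograd} in all dimensions for every continuous $W$ comparable to $\dist(\cdot,\W)^p$ with $p\ge2$. Our second result concerns a continuum of wells.

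\begin{theorem}\label{mainAG}
Let $v=\nabla u$ with $u$ scalar, let $n=1$ and $p=4$, and let $F$ be continuous with
\begin{equation}\label{growthAG}
\frac1C\Big(|P|^2+(1-|v|^2)^2\Big)\le F(P,v)\le C\Big(|P|^2+(1-|v|^2)^2\Big).
\end{equation}
Then $E_{abst}(v^+,v^-,\nu)=E_{per}(v^+,v^-,\nu)$ whenever $v^+\neq v^-$ are unit vectors with $v^+-v^-$ parallel to $\nu$. If $F\in C^1$, as in \eqref{AG}, and $\Omega$ is a bounded Lipschitz domain, then the $\Gamma$-limit exists and equals $K_{per}$ at every $\nabla u\in BV(\Omega;S^{N-1})$.
\end{theorem}

Our third result disproves the general conjecture and answers the general question in the negative. Let $Q=(-\frac12,\frac12)^N$.

\begin{theorem}\label{counter}
For every $N\ge2$ and every integer $r\ge1$ there are $k$ and a nonnegative $W\in C^r(\R^{k\times N})$, with $\frac1C|\xi|^2-C\le W(\xi)\le C(1+|\xi|^2)$, for which \eqref{twograd} has the following properties in the $L^2$ topology for $\nabla u$.
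\begin{itemize}
\item[(i)] There are zeros $v^\pm$ of $W$ with $0=E_{abst}(v^+,v^-,e_N)<E_{per}(v^+,v^-,e_N)<\infty$.
\item[(ii)] There is a piecewise constant gradient $v$ on $Q$, with two flat interfaces, such that
\[
K^*(v)=0<\big(\Gamma\text{-}\liminf I_\e(\cdot\,;Q)\big)(v)<\infty .
\]
Moreover, $Q$ is the union of two open boxes on each of which the $\Gamma$-limit at $v$ is zero.
\end{itemize}
\end{theorem}

By (ii), the $\Gamma$-limit is not subadditive as a set function, so no surface density represents it.

The positive results are proved by making an optimal sequence periodic. A linear cut-off is too expensive for this, since $u_\e$ need not lie within $O(\e)$ of its limit. We truncate the values of $u_\e$ instead. For two wells we take the median of $u_\e$ and two barriers, and control the new interfaces by counting them on lines normal to the jump (Section \ref{s2}). For \eqref{AG} the barriers are polyhedral solutions of the eikonal equation (Section \ref{s3}). As in \cite{CFL,CS,D}, we use the fact that an optimal sequence is also optimal on subdomains. The example (Section \ref{s4}) combines Korn's inequality with Whitney's arcs of critical points \cite{Wh}. Mather \cite{M} used such arcs to build potentials with a connected zero set of positive geodesic diameter.

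\begin{remark}
We do not treat three or more isolated wells, two wells with $\xi^+=\xi^-$, or frame-indifferent wells. For \eqref{AG} we say nothing about limits outside $BV$. Notation and some standard tools are collected in the Appendix.
\end{remark}

\section{The periodic lower bound for two wells}\label{s2}

In this section we assume the hypotheses of Theorem \ref{main}. After a rotation, $\nu=e_N$ and $Q(\nu)=Q$. After subtracting a constant from $v$, we have $A^\pm=\pm A$.

We regard $v$ as a tuple of closed differential forms. The rows of $\nabla u$ are $1$-forms, the rows of $h$ are $(N-1)$-forms, and the entries of $\psi$ are $N$-forms. The conditions on the wells say that $\dd x_N\wedge A=0$. Hence $A=\dd x_N\wedge\alpha$ for a constant tuple $\alpha$. Put
\[
w=\frac{2\,a\cdot u}{|a|^2},\qquad z=v-\dd w\wedge\alpha .
\]
Both $\nabla w$ and $z$ are linear functions of $v$, and $z$ is closed. At $v=\pm A$ we have $\nabla w=\pm e_N$ and $z=0$. In particular $|z|\le C\dist(v,\W)$.

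We write $\E=I_1$ for the energy at unit scale. Thus $I_\e(v;U)=\e^{N-1}\E(v(\e\,\cdot);U/\e)$.

\begin{lemma}\label{local}
If $U$ is a ball of radius $2$ or $3$, then
\[
\sum_{j=1}^n\int_U|\nabla^jv|^q+\min_\pm\int_U|v\mp A|^p\le C\,\E(v;U).
\]
\end{lemma}

\begin{proof}
Let $U^+=\{x\in U:|v-A|\le|v+A|\}$. By symmetry we may assume $|U^+|\ge|U|/2$.

Suppose first that $n=1$. It suffices to show $|U\setminus U^+|\le C\E(v;U)$, and we may assume that $\E(v;U)$ is small. The function $\varphi=\min\{1,(2|v-A|/|A|-1)^+\}$ equals $1$ on $U\setminus U^+$. By Chebyshev's inequality it vanishes on at least a quarter of $U$. Poincar\'e's inequality gives $|U\setminus U^+|\le\int_U\varphi^q\le C\int_U|\nabla v|^q$.

Suppose next that $p=q$. There is a polynomial $\pi$ of degree less than $n$ with $\|v-\pi\|^p_{W^{n,p}(U)}\le C\E(v;U)$. Hence $\int_{U^+}|\pi-A|^p\le C\E(v;U)$. A nonzero polynomial vanishes only on a null set, so by compactness $\|\pi-A\|_{W^{n,p}(U)}\le C\|\pi-A\|_{L^p(U^+)}$, uniformly over sets with $|U^+|\ge|U|/2$.
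\end{proof}

Set $\bar w=w*\rho$ and $e(x)=\E(v;B_2(x))$, where $\rho$ is the even mollifier fixed in the Appendix. By Lemma \ref{local} there is a sign $s(x)\in\{\pm1\}$ such that
\begin{equation}\label{point}
|\nabla\bar w-s(x)e_N|^p+|\nabla^2\bar w|^q\le Ce(x)\quad\text{on }B_1(x).
\end{equation}
Fix $\delta_0>0$ so small that $e(x)<\delta_0$ implies $|\nabla\bar w-s(x)e_N|\le\frac12$ on $B_1(x)$. Let $\Theta$ be smooth, odd and nondecreasing, with $\Theta=1$ on $[\frac12,\infty)$, and put $\chi=\Theta(\partial_N\bar w)$. Then
\begin{equation}\label{chi}
|\nabla\chi(x)|+\int_{B_1(x)}|v-\chi A|^p\le Ce(x).
\end{equation}
Indeed, if $e(x)<\delta_0$ then $\chi=s(x)$ on $B_1(x)$. Otherwise $1+e(x)^{1/q}\le Ce(x)$.

\begin{lemma}\label{compact}
Let $U$ be bounded and open, and let $I_\e(v_\e;U)$ be bounded along a sequence $\e\to0$. Then a subsequence converges in $L^p_{loc}(U)$ to $\chi_0A$, where $\chi_0\in BV(U;\{\pm1\})$ and $\nabla'\chi_0=0$.
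\end{lemma}

\begin{proof}
Apply \eqref{chi} to $v_\e(\e\,\cdot)$, integrate, and scale back. We obtain functions $\chi_\e$ with $|\chi_\e|\le1$ such that, for $U'\Subset U$ and small $\e$,
\[
\int_{U'}|\nabla\chi_\e|\le C,\qquad\int_{U'}|v_\e-\chi_\e A|^p\le C\e .
\]
Here $C$ does not depend on $U'$. The compactness follows. The limit takes values in $\W$, and $\chi_0e_N$ is a limit of gradients, so $\nabla'\chi_0=0$.
\end{proof}

Let $\sigma=E_{abst}(A,-A,e_N)$, which is finite. Choose a sequence realizing $\sigma$ and rescale it, with $R+20=1/\e$. We get fields $v=v_R\in\B(Q_{R+20})$, for a sequence $R\to\infty$, with
\begin{equation}\label{opt}
\E(v;Q_{R+20})=(\sigma+o(1))R^{N-1},\qquad v(R\,\cdot)\to\sgn(x_N)A\ \text{ in }L^p(Q).
\end{equation}
Put
\[
H=R^{1-1/p},
\]
and choose $L$ with $L/\log R\to1$ and $R/L$ an integer. Divide $Q'_R$ into cubes $T$ of side $L$, and let $T^\circ$ be the concentric cube of side $L-20$.

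We say that a property holds for \emph{most} $x'\in Q'_R$, or for most $T$, if the exceptions fill a set of measure $o(R^{N-1})$. By Chebyshev's inequality, a nonnegative function with integral $o(R^{N-1})$ over $Q'_R$ is uniformly $o(1)$ at most points.

\begin{proposition}\label{flat}
There are a set $G$ containing most $x'$, a family $\mathcal T$ containing most $T$, boxes
\[
S_T=T^\circ\times(t_T-L,t_T+L),\qquad |t_T|\le R/8\qquad(T\in\mathcal T),
\]
and a function $w_0=|x_N-t_0|+c_0$ with $|t_0|\le R/6$, such that the following hold uniformly for $f=\bar w-w_0$.
\begin{itemize}
\item[(i)] If $T\in\mathcal T$, then $\E(v;S_T)\ge(\sigma-o(1))L^{N-1}$, and $f=o(H)$ on $S_T+B_8$.
\item[(ii)] If $x'\in G$, then $f(x',t)=o(H)$ for $|t|<R/2$, and $t\,\partial_N\bar w(x',t)>0$ for $R/4\le|t|<R/2$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the boxes.} Let $m_i$ be the mean of $\partial_Nw$ over $T^\circ\times(iL,(i+1)L)$, and let $i_0=\lfloor R/(10L)\rfloor$. By \eqref{opt}, for most $T$ the mean of $\partial_Nw$ is negative over $T^\circ\times(-i_0L,0)$ and positive over $T^\circ\times(0,i_0L)$. For such $T$ there is $i$ with $|i|\le i_0$ and $m_{i-1}\le0<m_i$. Put $t_T=iL$.

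Suppose that $\E(v;S_T)\le(\sigma-\delta)L^{N-1}$ along a sequence of these boxes, for some $\delta>0$. Translate the boxes to the origin and shrink them by the factor $L$. By Lemma \ref{compact}, a subsequence of the rescaled fields converges locally on $Q'_1\times(-1,1)$ to $\chi_0(x_N)A$. The means also converge, because $\dist(v,\W)\to0$ in $L^p$ after rescaling. So $\chi_0$ has mean at most $0$ on $(-1,0)$ and at least $0$ on $(0,1)$. It therefore has a jump from $-1$ to $1$. Theorem \ref{pol}(a), applied on an exhaustion of the box, shows that the lower limit of the rescaled energies is at least $\sigma$. This contradiction proves the energy bound in (i).

Summing that bound and using \eqref{opt}, we get
\begin{equation}\label{outside}
\E\Big(v;Q_{R+20}\setminus\bigcup_{T\in\mathcal T'}S_T\Big)\le(\sigma\vartheta+o(1))R^{N-1}
\end{equation}
for every family $\mathcal T'$ of these cubes that omits a fraction $\vartheta$ of all cubes.

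\emph{Step 2: vertical lines.} Let $J_T=(t_T-L-2,t_T+L+2)$. For most $x'$, the point $x'$ lies in $T^\circ$ for one of the cubes above, and
\begin{gather*}
\E\big(v;T\times(-\tfrac R2,\tfrac R2)\big)\le L^N,\qquad
\int_{(-R/2,R/2)\setminus J_T}e(x',t)\,dt=o(1),\\
\frac1R\int_{-R/2}^{R/2}|\partial_N\bar w(x',t)-\sgn t|\,dt=o(1).
\end{gather*}
The first and third statements follow from \eqref{opt}. The second follows from \eqref{outside}, since $B_2(x',t)$ meets no box when $x'\in T^\circ$ and $t\notin J_T$.

Fix such an $x'$. By the first statement and \eqref{point}, the oscillation of $\bar w$ on $S_T+B_8$ is at most $CL^{N+1}=o(H)$.

By the second statement and \eqref{chi}, $\chi(x',\cdot)$ has variation $o(1)$ on each of the two intervals forming $(-R/2,R/2)\setminus J_T$. By the third, it takes the value $1$ on the upper interval and $-1$ on the lower one. So on these intervals $\partial_N\bar w$ has the sign of $t-t_T$, and \eqref{point} gives $|\partial_N\bar w-\sgn(t-t_T)|\le Ce^{1/p}$. By H\"older's inequality the integral of this error is $o(R^{1-1/p})$. Consequently, for some number $c(x')$,
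\begin{equation}\label{line}
\bar w(x',t)=|t-t_T|+c(x')+o(H)\qquad\text{for all }|t|<R/2 .
\end{equation}

\emph{Step 3: horizontal slices.} By \eqref{outside} we can choose $t^\pm$ with $R/4<\pm t^\pm<R/2$ and $\int_{Q'_R}e(x',t^\pm)\,dx'=o(R^{N-2})$. Let $c^\pm$ be the mean of $\bar w(\cdot,t^\pm)$. Since $|\nabla'\bar w|^p\le Ce$, Poincar\'e's inequality gives
\[
\int_{Q'_R}|\bar w(x',t^\pm)-c^\pm|^p\,dx'=o(R^{p+N-2})=o(H^pR^{N-1}).
\]
Thus $\bar w(x',t^\pm)=c^\pm+o(H)$ for most $x'$. Let $G$ be the set of points that satisfy this and the conditions of Step 2.

Evaluating \eqref{line} at $t^+$ and $t^-$ shows that $t_T=t_0+o(H)$ and $c(x')=c_0+o(H)$ on $G$, with $t_0,c_0$ independent of $x'$. This proves (ii). Let $\mathcal T$ be the family of cubes that meet $G$. The oscillation bound of Step 2 then completes the proof of (i).
\end{proof}

\begin{proposition}\label{periodic}
We have $E_{per}(A,-A,e_N)\le\sigma$.
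\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1/10)$. Constants $C$ do not depend on $\kappa$, while $o(\cdot)$ refers to $R\to\infty$ with $\kappa$ fixed. We call a quantity \emph{small} if it is at most $(C\kappa+o(1))R^{N-1}$.

\emph{Step 1: the competitor.} Choose $\theta\in C_c^\infty(Q_{(1-\kappa)R})$ with $0\le\theta\le1$, with $\theta=1$ on $Q_{(1-2\kappa)R}$, and with $|\nabla^j\theta|\le C(\kappa R)^{-j}$. Put $\phi=\kappa^2H\theta$. For a number $\lambda\in(0,\kappa^2H/4)$, to be chosen in Step 3, define
\[
\tilde w=\max\big\{w_0+\lambda-\phi,\ \min\{\bar w,\ w_0+\lambda+\phi\}\big\}.
\]
Let $\mathcal P$ be the operator of Theorem \ref{CM}, and put $z_R=z(R\,\cdot)$ and $Z(x)=R\,(\mathcal Pz_R)(x/R)$. Then $\dd Z=z$ in $Q_R$. Define
\[
\hat v=\dd(\tilde w*\rho)\wedge\alpha+\mathcal R,\qquad
\mathcal R=\dd\big(\theta(w-\bar w*\rho)\big)\wedge\alpha+\dd(\theta Z).
\]
The field $\hat v$ is closed. Near $\partial Q_R$ it equals the one-dimensional profile $\dd(w_0*\rho)\wedge\alpha$. So it extends to a closed field that is $R$-periodic in $x'$ and equals $\pm A$ for $\pm x_N\ge R/2$.

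Let $D$ be the set of $x\in Q_R$ for which $B_1(x)$ is not contained in $\{\theta=1\}\cap\{|f-\lambda|\le\phi\}$. On $Q_R\setminus D$ we have $\tilde w*\rho=\bar w*\rho$. Hence $\hat v$ and $v$ agree a.e.\ there, together with their derivatives. By \eqref{opt} and Lemma \ref{cell}, it suffices to prove that $\E(\hat v;D)$ is small and then let $\kappa\to0$.

Let $S$ be the union of the boxes $S_T$ with $T\in\mathcal T$ and $T\subset Q'_{(1-2\kappa)R}$. On $S+B_8$ we have $\theta=1$ and, by Proposition \ref{flat}(i), $|f-\lambda|<\phi$. Thus $D$ does not meet $S+B_7$. By \eqref{outside},
\begin{equation}\label{small}
\E(v;D+B_4)\quad\text{and}\quad\int_{Q_R\setminus(S+B_7)}e\,dx\quad\text{are small.}
\end{equation}

\emph{Step 2: the remainder.} We claim that $\int_D\big(|\mathcal R|^p+\sum_{j=1}^n|\nabla^j\mathcal R|^q\big)$ is small.

Since $\rho$ is even, $y=w-w*\rho*\rho$ does not change when an affine function is subtracted from $w$. Lemma \ref{local} and Poincar\'e's inequality therefore give
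\[
\int_{B_1(x)}\Big(|y|^p+|\nabla y|^p+\sum_{j=0}^{n+1}|\nabla^jy|^q+|z|^p+\sum_{j=1}^n|\nabla^jz|^q\Big)\le C\E(v;B_3(x)).
\]
Integrate over $x\in D+B_1$ and use \eqref{small}. This controls all terms that come from $\theta y$, and all terms of $\dd(\theta Z)$ in which no derivative falls on $\theta$.

It remains to bound $|\nabla\theta||Z|$ in $L^p$, and $|\nabla^i\theta||\nabla^jZ|$ in $L^q$ for $i\ge1$, $i+j\ge2$ and $j\le n$.

The sequence $R^{1/p}z_R$ is bounded in $L^p(Q)$. By \eqref{outside}, its norm outside a set of vanishing measure tends to $0$. Since $p>1$, it tends weakly to $0$. The operator $\mathcal P$ is compact on $L^p(Q)$, so $\|\mathcal Pz_R\|_{L^p}^p=o(1/R)$. Hence $\int_{Q_R}|\nabla\theta|^p|Z|^p=o(R^{N-1})$.

Next, $\|z\|^q_{W^{n,q}(Q_R)}\le CR^N$. Theorem \ref{CM} and scaling give
\[
R^{-q}\|Z\|_{L^q(Q_R)}^q+\sum_{j=1}^n\|\nabla^jZ\|^q_{L^q(Q_R)}\le CR^N .
\]
So the $L^q$ terms contribute $O(R^{N-q})=o(R^{N-1})$. The claim follows.

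\emph{Step 3: the truncated function.} By \eqref{growth} and Step 2, it remains to show that $\int_D\mathcal G$ is small, where
\[
\mathcal G=\dist\big(\nabla(\tilde w*\rho),\{\pm e_N\}\big)^p+\sum_{j=2}^{n+1}|\nabla^j(\tilde w*\rho)|^q .
\]
Put $\mu(x)=e(x)^{1/p}+\|\nabla\phi\|_\infty$. Since $\|\nabla\phi\|_\infty\le C\kappa R^{-1/p}$, the integral $\int_D\mu^p$ is small, and $\int_{Q_R}\mu^p\le CR^{N-1}$.

Almost everywhere, $\nabla\tilde w$ is one of $\nabla\bar w$ and $\nabla w_0\pm\nabla\phi$. So \eqref{point} gives $\mathcal G\le C(1+\mu^p)$. The points of $D$ where $e\ge\delta_0$ thus make a small contribution. At the other points $\mu\le C$, and we distinguish three cases.

(a) \emph{Suppose that $|x_N-t_0|\ge1$ and that $|f-\lambda|\ne\phi$ throughout $B_1(x)$.} On this ball $\tilde w$ is one of the three functions $\bar w$ and $w_0+\lambda\pm\phi$, and $w_0$ is affine. Hence $\mathcal G(x)\le C\mu(x)^p+C\|\nabla^2\phi\|_\infty^q$. As $\|\nabla^2\phi\|_\infty\le C/R$, the contribution is small.

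(b) \emph{Suppose that $|x_N-t_0|\ge1$, that $|f-\lambda|=\phi$ somewhere in $B_1(x)$, and that $s(x)=\sgn(x_N-t_0)$.} On this ball $|\nabla f|+|\nabla\phi|+|\nabla\tilde w-s(x)e_N|\le C\mu(x)$. Therefore
\[
\mathcal G(x)\le C\mu(x)^q,\qquad\big||f(x)-\lambda|-\phi(x)\big|\le C\mu(x).
\]
For fixed $x$, the second inequality confines $\lambda$ to a set of length $C\mu(x)$. Let $b=\min\{p,2\}$, so that $1<b\le1+q$. By H\"older's inequality, the average over $\lambda$ of the contribution of this case is at most
\[
\frac{C}{\kappa^2H}\int_{Q_R}\mu^b\le\frac{C}{\kappa^2H}R^{N-b/p}=C\kappa^{-2}R^{N-1-(b-1)/p}=o(R^{N-1}).
\]
We choose $\lambda$ for which the contribution does not exceed its average. All other estimates are uniform in $\lambda$.

(c) \emph{All remaining points.} They lie in the set $X$ of those $x\in D$ with $e(x)<\delta_0$ for which either $|x_N-t_0|<1$, or
\begin{equation}\label{kink}
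\sgn(x_N-t_0)\,\partial_N\bar w(x)\le-\tfrac12\quad\text{and}\quad\big||f(x)-\lambda|-\phi(x)\big|\le4 .
\end{equation}
Their contribution is at most $C|X|$.

\emph{Step 4: the measure of $X$ is small.} First let $x'\in G\cap Q'_{(1-3\kappa)R}$, and suppose that $x=(x',t)\in X$. Proposition \ref{flat}(ii) forces $|t|<R/4$ and $f(x)=o(H)$. Since $e(x)<\delta_0$, the gradient of $f$ is bounded on $B_1(x)$. So $\theta=1$ and $|f-\lambda|<\phi$ on that ball, contrary to $x\in D$. Thus these vertical lines miss $X$. The set of the remaining $x'$ has small measure.

Now fix any $x'$. From the vertical segment over $x'$ remove the point $t_0$ and the intersection with $S+B_7$. At most three intervals remain. Within them, consider those connected components of the set
\[
\{t:\sgn(t-t_0)\,\partial_N\bar w(x',t)<0\}
\]
that contain a point satisfying \eqref{kink}. Such a component is either one of the three intervals, or it has an endpoint where $\partial_N\bar w=0$. In the latter case $\chi$ has variation at least $1$ on it. By \eqref{chi}, the number of these components is at most
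\[
3+C\int_{\{t:\,(x',t)\in Q_R\setminus(S+B_7)\}}e(x',t)\,dt .
\]
On each component, $\partial_Nf=\partial_N\bar w-\sgn(t-t_0)$ has constant sign and modulus at least $1$, while $|\partial_N\phi|\le\frac12$. Both functions $f-\lambda\pm\phi$ are therefore monotone there, with slope of modulus at least $\frac12$. So \eqref{kink} holds on a part of the component of length at most $32$.

The condition $|t-t_0|<1$ adds length $2$ on each line. Integrating over the remaining $x'$ and using \eqref{small}, we find that $|X|$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{periodic} gives $E_{abst}=E_{per}$ for the normal $\nu$. Exchanging the wells gives it for $-\nu$.

Let $v_\e\to v$ in $L^p(\Omega)$ with $\liminf I_\e(v_\e;\Omega)<\infty$. By Lemma \ref{compact}, $v\in\B(\Omega)\cap BV(\Omega;\W)$, and its jumps have normal $\pm\nu$. Theorem \ref{pol}(a) gives $\liminf I_\e(v_\e;\Omega)\ge K^*(v)=K_{per}(v)$.

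Conversely, let $v\in\B(\Omega)\cap BV(\Omega;\W)$. Then $z=0$, so $v=\dd w\wedge\alpha$. Extending $w$ by Lemma \ref{ext} gives the extension of $v$ required in Theorem \ref{pol}(b). This finishes the proof if $F\in C^1$.

For continuous $F$, choose smooth functions $\tilde F_j$ with $F\le\tilde F_j\le F+1/j$. The right-hand side of \eqref{growth} is $C^1$ near the two zeros of $F$. Patch it to $\tilde F_j$ by a smooth cut-off in the $1/j$-neighborhoods of these zeros. We get $C^1$ functions $F_j\ge F$ that vanish at the two zeros and converge uniformly to $F$. By Theorem \ref{pol}(b), $(\Gamma\text{-}\limsup I_\e)(v)$ is at most the value of $K_{per}(v)$ computed with $F_j$. Testing with a fixed periodic profile shows that the two surface densities for $F_j$ converge to those for $F$.
\end{proof}

\section{The periodic lower bound for the Aviles--Giga functional}\label{s3}

In this section we assume \eqref{growthAG}, and we write $I_\e(\varphi;U)$ for the energy of $\nabla\varphi$. Fix a smooth convex function $\mathfrak m$ with $\mathfrak m(t)=t^+$ for $|t|\ge1$, and set
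\[
{\max}_\e(\varphi_1,\varphi_2)=\varphi_2+\e\,\mathfrak m\Big(\frac{\varphi_1-\varphi_2}\e\Big),\qquad
{\min}_\e(\varphi_1,\varphi_2)=-{\max}_\e(-\varphi_1,-\varphi_2).
\]
Then $\max\le\max_\e\le\max+\e$. The gradient of either function is a convex combination of $\nabla\varphi_1$ and $\nabla\varphi_2$.

\begin{lemma}\label{lattice}
Let $\varphi_1,\varphi_2\in W^{2,2}\cap W^{1,4}(U)$, and let $J$ be a bounded interval. There is $t\in J$ such that
\begin{multline*}
I_\e\big({\max}_\e(\varphi_1,\varphi_2+t);U\big)\le I_\e(\varphi_1;U)+I_\e\big(\varphi_2;U\cap\{\varphi_1<\varphi_2+t\}\big)\\
+\frac C{|J|}\Big(\e I_\e(\varphi_1;U)+\e I_\e(\varphi_2;U)+\int_U|\nabla\varphi_1-\nabla\varphi_2|^4\Big).
\end{multline*}
The same holds for $\min_\e$, with the set $\{\varphi_1>\varphi_2+t\}$.
\end{lemma}

\begin{proof}
Outside $U_t=\{|\varphi_1-\varphi_2-t|<\e\}$, the new function is $\varphi_1$ or $\varphi_2+t$. On $U_t$, its Hessian is a convex combination of the two Hessians plus a term bounded by $C|\nabla\varphi_1-\nabla\varphi_2|^2/\e$. We also have
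\[
1-|\tau\xi_1+(1-\tau)\xi_2|^2=\tau(1-|\xi_1|^2)+(1-\tau)(1-|\xi_2|^2)+\tau(1-\tau)|\xi_1-\xi_2|^2 .
\]
So on $U_t$ the new value of $F$ is at most a constant times the sum of the two old values and $|\nabla\varphi_1-\nabla\varphi_2|^4$. Each point lies in $U_t$ for a set of $t$ of length $2\e$. Averaging over $t\in J$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainAG}]
Rotate so that $\nu=e_N$. Replacing $u$ by $-u$ and $F(P,v)$ by $F(-P,-v)$ if necessary, we may assume that $v^\pm$ are the gradients of
\[
u_0=\xi\cdot x'-s|x_N|,\qquad s=\sqrt{1-|\xi|^2}>0 .
\]
Let $\sigma=E_{abst}(v^+,v^-,e_N)$ and fix a small $\delta>0$. Constants may depend on $\xi$ but not on $\delta$.

\emph{Step 1: a barrier.} For $1\le i\le N-1$ put $s_i^\pm=\sqrt{1-|\xi\pm\delta e_i|^2}$, and define
\[
g=\max_{i,\pm}\Big((\xi\pm\delta e_i)\cdot x'-s_i^\pm|x_N|-\frac\delta2\Big).
\]
This function is piecewise affine, with $|\nabla g|=1$ and $|\nabla g-\nabla u_0|\le C\delta$ a.e. For $|j|\le4$ let
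\[
\Pi_j=\{g-u_0<j\delta^2\},\qquad\Pi=\Pi_4 .
\]
The section of $\Pi_j$ at height $x_N$ is a box, possibly empty, whose $i$-th side has length
\[
1+2j\delta-\frac{2s-s_i^+-s_i^-}{\delta}|x_N|\le1+2j\delta-\delta|x_N| .
\]
Here we used $\partial_{ii}\sqrt{1-|\xi|^2}\le-1$. The center of the box moves linearly in $|x_N|$, with bounded speed.

Thus each half $\Pi\cap\{\pm x_N>0\}$ lies in the image, under a bounded shear, of a box with $N-1$ sides of length $2$ and one side of length $2/\delta$. It follows that $|\Pi|\le C/\delta$. It also follows that the faces between the affine pieces of $g$ have total area at most $C/\delta$ in $\overline\Pi$.

Let $g_\e=g*\rho_\e$ and $u^0_\e=u_0*\rho_\e$. In the strip $\{|x_N|<\e\}$ their energy densities are at most $C/\e$. Outside the strip, the density of $u^0_\e$ vanishes. That of $g_\e$ is at most $C\delta^2/\e$ within distance $\e$ of the faces, and zero elsewhere. Hence, as $\e\to0$,
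\begin{equation}\label{weak}
I_\e\big(g_\e;\Pi\cap\{|x_N|\ge\e\}\big)\le C\delta+o(1).
\end{equation}

\emph{Step 2: gluing.} Choose a cube $Q_M\supset\overline\Pi$. Rescaling a sequence that realizes $\sigma$, and adding constants, we get $u_\e\to u_0$ in $W^{1,4}(Q_M)$ with $I_\e(u_\e;Q_M)\to\sigma M^{N-1}$. Theorem \ref{pol}(a) on $Q_M\setminus\overline\Pi$ gives
\[
I_\e(u_\e;\Pi)\le\sigma(1+8\delta)^{N-1}+o(1).
\]
Use Lemma \ref{lattice} twice on $\Pi$, to choose $t_1\in(0,\delta^2)$ and $t_2\in(\delta^2,2\delta^2)$ in
\[
y_\e={\max}_\e(u_\e,g_\e+t_1),\qquad\hat u_\e={\min}_\e(y_\e,u^0_\e+t_2).
\]
In both applications the integral of the fourth power is at most $C\delta^4|\Pi|+o(1)$. So the last term in the lemma is at most $C\delta+o(1)$.

At a point of $\Pi_{-2}$ where $|u_\e-u_0|\le\delta^2/2$, we have $u_\e>g_\e+t_1$ and $y_\e<u_\e^0+t_2$ for small $\e$. Let $Y$ be the set of all other points of $\Pi\cap\{|x_N|<\e\}$. Convergence in $W^{1,4}$ implies that $u_\e\to u_0$ in $L^4$ on horizontal slices, uniformly in the height. Together with the description of the sections, this gives $|Y|/\e\le C\delta+o(1)$.

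By this bound and \eqref{weak}, the second term in the lemma is also at most $C\delta+o(1)$ in both applications. Therefore
\[
I_\e(\hat u_\e;\Pi)\le\sigma(1+8\delta)^{N-1}+C\delta+o(1).
\]

\emph{Step 3: periodicity.} On $\Pi\setminus\Pi_3$ we have $y_\e\ge u_0+3\delta^2-\e$. So for small $\e$ the function $\hat u_\e-u^0_\e-t_2$ has compact support in $\Pi$.

The translates of $\Pi$ by $(1+8\delta)\mathbb Z^{N-1}\times\{0\}$ are disjoint. Add the corresponding translates of this function to $u^0_\e$. The sum has a periodic gradient, equal to $v^\pm$ for large $\pm x_N$. The translates of $\Pi$ cover all but a fraction $O(\e)$ of the strip $\{|x_N|<\e\}$. So the energy per period is $I_\e(\hat u_\e;\Pi)+o(1)$. Lemma \ref{cell} gives $E_{per}\le\sigma+C\delta$, and we let $\delta\to0$.

The statement about the $\Gamma$-limit now follows from Theorem \ref{pol} and Lemma \ref{ext}.
\end{proof}

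\section{An example where the abstract lower bound is not sharp}\label{s4}

We build a potential for which an interface costs nothing once a parameter $t$ is slightly positive. The parameter is an infinitesimal rotation. It is therefore almost constant in space, and it has mean zero in every periodic profile.

Fix $r\ge1$. Let $\beta\in C^r(\R)$ be bounded and nondecreasing, with $\beta(t)=(t^+)^{r+1}$ for $t\le1$.

\begin{lemma}\label{arc}
There are an integer $m$, an arc $\gamma:[0,1]\to\R^m$, a Lipschitz function $\Phi\in C^1(\R^m)$ and a bounded nonnegative $V\in C^r(\R\times\R^m)$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi(\gamma(s))=s$ for all $s\in[0,1]$.
\item[(ii)] $V(t,\cdot)$ vanishes on the arc for every $t$, and on a neighborhood of the arc for every $t>0$.
\item[(iii)] $|\nabla\Phi(z)|^2\le C\big(V(t,z)+(t^+)^2\big)$ for all $t$ and $z$.
\end{itemize}
\end{lemma}

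\begin{proof}
Let $M=(r+1)^2+1$. By Assouad's embedding theorem \cite{As}, there are $m$ and $\gamma:[0,1]\to\R^m$ with
\[
C^{-1}|s-s'|^{1/M}\le|\gamma(s)-\gamma(s')|\le C|s-s'|^{1/M}.
\]
Let $\Sigma$ be the image of $\gamma$, and let $d=\min\{1,\dist(\cdot,\Sigma)\}$.

The function $\Phi(\gamma(s))=s$ satisfies $|\Phi(z)-\Phi(z')|\le C|z-z'|^M$ on $\Sigma$. By Whitney's extension theorem \cite[Chapter VI, \S2]{St}, it extends to a function in $C^{M-1,1}(\R^m)$ with bounded derivatives, whose derivatives of orders $1,\dots,M-1$ vanish on $\Sigma$. Hence $|\nabla\Phi|\le Cd^{(r+1)^2}$.

Let $\Delta$ be the regularized distance to $\Sigma$ \cite[Chapter VI, \S2]{St}. It is comparable to $\dist(\cdot,\Sigma)$, and off $\Sigma$ it is smooth with $|\nabla^j\Delta|\le C_j\Delta^{1-j}$. So $g=\beta(\Delta)$ is of class $C^r$ and is comparable to $d^{r+1}$. Define
\[
V(t,z)=\beta\big(g(z)-\beta(t)\big).
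\]
This function vanishes exactly where $g(z)\le\beta(t)$, which gives (ii). Since $\beta(t)$ is comparable to $\min\{t^+,1\}^{r+1}$, we have
\[
|\nabla\Phi|^2\le C\beta(g)\le C\big(V+\beta(\beta(t))\big)\le C\big(V+(t^+)^2\big).\qedhere
\]
\end{proof}

Let $k=N+2m$ and write $u=(\varphi,U_1,U_2)$, with $\varphi\in\R^N$ and $U_1,U_2\in\R^m$. Put $t=\partial_1\varphi_2$ and $z_i=\partial_NU_i$, and define
\begin{equation}\label{W}
W(\nabla u)=|\nabla\varphi+\nabla\varphi^T|^2+V(t,z_1)+V(-t,z_2)+\omega(\nabla u).
\end{equation}
Here $\omega\ge0$ is smooth, vanishes on a ball large enough to contain all gradients constructed below, and equals $|\xi|^2$ outside a larger ball. Then $W$ has the regularity and growth stated in Theorem \ref{counter}. From now on $I_\e$ is the functional \eqref{twograd} with this $W$.

\begin{lemma}\label{korn}
Let $u\in W^{2,2}(Q;\R^k)$, and let $\bar t$ be the mean of $t$ over $Q$. Then for every $\e>0$,
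\[
\int_Q|\nabla(\Phi\circ z_i)|\le CI_\e(\nabla u;Q),
\]
with $i=1$ if $\bar t\le0$, and with $i=2$ if $\bar t\ge0$.
\end{lemma}

\begin{proof}
By Korn's inequality, $\nabla\varphi$ differs from a constant matrix by at most $C\|\nabla\varphi+\nabla\varphi^T\|_{L^2(Q)}$ in $L^2(Q)$. Hence $\int_Q|t-\bar t|^2\le C\int_QW(\nabla u)$.

If $\bar t\le0$, then $t^+\le|t-\bar t|$, and Lemma \ref{arc}(iii) gives $\int_Q|(\nabla\Phi)(z_1)|^2\le C\int_QW(\nabla u)$. Young's inequality now yields
\[
\int_Q|\nabla(\Phi\circ z_1)|\le\int_Q\e|\nabla^2u|^2+\frac1\e|(\nabla\Phi)(z_1)|^2\le CI_\e(\nabla u;Q).
\]
The case $\bar t\ge0$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
For $i,j\in\{0,1\}$, let $A_{ij}$ be the matrix with
\[
\nabla\varphi=0,\qquad\nabla U_1=\gamma(i)\otimes e_N,\qquad\nabla U_2=\gamma(j)\otimes e_N .
\]
These matrices are zeros of $W$, and any two are compatible across horizontal planes.

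\emph{A single interface costs nothing.} Let $0<\tau<1$. By Lemma \ref{arc}(ii) there is a smooth curve $\zeta_\tau$ on which $V(\tau,\cdot)=0$, which stays within distance $1$ of the arc, and which equals $\gamma(0)$ on $(-\infty,-1]$ and $\gamma(1)$ on $[1,\infty)$. Take
\[
\varphi=\tau(x_1e_2-x_2e_1),\qquad U_1=\int_0^{x_N}\zeta_\tau(s/\sqrt\e)\,ds,\qquad U_2=\gamma(0)\,x_N .
\]
Then $t=\tau$ and $W(\nabla u)\equiv0$. So the energy on any fixed box is at most $C_\tau\sqrt\e$.

Let $\tau=\tau_\e\to0$ slowly enough. The energy then tends to $0$, and $\nabla u$ converges to the flat jump from $A_{00}$ to $A_{10}$. The same construction, with $-\tau$ in place of $\tau$ and the curve placed in $z_2$, treats the jump from $A_{10}$ to $A_{11}$. Thus each of these jumps, taken alone, has $\Gamma$-limit zero on every box. In particular
\[
E_{abst}(A_{10},A_{00},e_N)=E_{abst}(A_{11},A_{10},e_N)=0 .
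\]

\emph{Proof of (i).} Let $\nabla u$ be admissible for $E_{per}(A_{10},A_{00},e_N)$. The function $\varphi(x+e_1)-\varphi(x)$ is constant, and it vanishes for $x_N\ge\frac12$. Hence $\bar t=0$. On every vertical segment of $Q$, the function $\Phi\circ z_1$ passes from $0$ to $1$. Lemma \ref{korn} gives $E_{per}(A_{10},A_{00},e_N)\ge1/C$. A one-dimensional profile shows that this number is finite.

\emph{Proof of (ii).} Let
\[
v=A_{00}\ \text{ for }x_N<-\tfrac14,\qquad v=A_{10}\ \text{ for }|x_N|<\tfrac14,\qquad v=A_{11}\ \text{ for }x_N>\tfrac14 .
\]
Then $K^*(v)=0$, and the $\Gamma$-limit at $v$ vanishes on $Q\cap\{x_N<\frac18\}$ and on $Q\cap\{x_N>-\frac18\}$. One-dimensional profiles give a finite upper bound on $Q$.

Let $\nabla u_\e\to v$ in $L^2(Q)$. Pass to a sequence that realizes the lower limit of the energies and along which $\bar t$ is always nonpositive or always nonnegative. For both $i=1$ and $i=2$, the functions $\Phi\circ z_i$ converge in $L^1(Q)$ to a function of total variation $1$. Lemma \ref{korn} and the lower semicontinuity of the total variation give $\liminf I_\e(\nabla u_\e;Q)\ge1/C$.
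\end{proof}

\appendix
\section{Notation and auxiliary results}

\noindent$\bullet$ We write $x=(x',x_N)$, and $\nabla'$ is the gradient in $x'$. We put $Q_R=(-R/2,R/2)^N$ and $Q'_R=(-R/2,R/2)^{N-1}$.

\noindent$\bullet$ $B_r(x)$ is the open ball of radius $r$ about $x$, and $B_r=B_r(0)$. The set $U+B_r$ is the $r$-neighborhood of $U$.

\noindent$\bullet$ $\rho\in C_c^\infty(B_1)$ is even and nonnegative with integral $1$, and $\rho_\e=\e^{-N}\rho(\cdot/\e)$.

\noindent$\bullet$ For $v\in BV$, $J_v$ is the jump set, $\nu_v$ is its normal, and $v^\pm$ are the one-sided traces.

\begin{theorem}[Costabel and McIntosh \cite{CM}]\label{CM}
There is a linear operator $\mathcal P$ on differential forms on $Q$, lowering the degree by one, such that $\dd\mathcal Pz=z$ for every closed form $z$ of positive degree. It is bounded from $W^{j,r}(Q)$ to $W^{j+1,r}(Q)$ for all integers $j\ge0$ and all $1<r<\infty$.
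\end{theorem}

\begin{lemma}\label{cell}
Assume that $F\le C(1+|v|^p+\sum_j|P_j|^q)$ and that $F(0,\dots,0,v^\pm)=0$. Let $\zeta\in\B(\R^N)\cap L^p_{loc}\cap W^{n,q}_{loc}$ be $\ell$-periodic in $x'$ and equal to $v^\pm$ for large $\pm x_N$. Then for every $\e>0$,
\[
E_{per}(v^+,v^-,e_N)\le\ell^{1-N}I_\e(\zeta;Q'_\ell\times\R).
\]
\end{lemma}

\begin{proof}
Mollification preserves the constraints, and by the growth bound the energies of the mollified fields converge. So we may assume that $\zeta$ is smooth. For a large integer $M$, the field $\zeta(M\ell\,\cdot)$ is admissible for $E_{per}$. Its energy on $Q$, with parameter $\e/(M\ell)$, is the right-hand side.
\end{proof}

\begin{lemma}\label{ext}
Let $\Omega$ be a bounded Lipschitz domain, and let $w\in W^{1,\infty}(\Omega)$ with $\nabla w\in BV(\Omega)$. Then $w$ has a compactly supported Lipschitz extension with $\nabla w\in BV(\R^N)$ and $|D^2w|(\partial\Omega)=0$.
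\end{lemma}

\begin{proof}
Take a locally finite partition of unity $\zeta_i\in C_c^\infty(\Omega)$ whose supports have bounded overlap, and put $y_i=\zeta_iw-(\zeta_iw)*\rho_{\e_i}$. Choose $\e_i$ so small that the supports of the $y_i$ are compact in $\Omega$, locally finite and of bounded overlap, and that
\begin{gather*}
\|y_i\|_{W^{1,1}}\le2^{-i},\qquad\|y_i\|_{W^{1,\infty}}\le C\|w\|_{W^{1,\infty}}+2^{-i},\\
|D^2y_i|(\R^N)\le2\int_\Omega\zeta_i\,d|D^2w|+2^{-i}.
\end{gather*}
This is possible because $w\nabla\zeta_i$ is continuous and $D^2(\zeta_iw)-\zeta_iD^2w$ belongs to $L^1$.

Then $y=\sum_iy_i$ is Lipschitz on $\R^N$, with $\nabla y\in BV(\R^N)$ and $|D^2y|(\partial\Omega)=0$. The function $w-y$ is smooth in $\Omega$, so it belongs to $W^{2,1}\cap W^{1,\infty}(\Omega)$. Extend it by Stein's operator \cite[Chapter VI, \S3]{St}, which is bounded on both spaces. Then multiply by a cut-off function and add $y$.
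\end{proof}

\end{document}
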